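\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
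\newcommand{\ww}{\mathfrak w}

\title[Quasi-Fuchsian groups and lattices]{Quasi-Fuchsian groups of any genus and Kleinian groups of finite covolume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a quasi-Fuchsian closed surface group of any genus and let $G$ be any Kleinian group of finite covolume. We prove that for every $M>1$, some finite index subgroup of $\Gamma$ is $M$-quasiconformally conjugate to a subgroup of $G$. This follows from a perturbation theorem for surface groups in Lie groups, whose proof uses neither good pants nor mixing. The same theorem gives Hitchin surface subgroups in every cocompact lattice of $\PSL(n,\R)$, and a new proof of the Ehrenpreis conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent\textbf{Main Result.}

Throughout, a surface group is the fundamental group of a closed orientable surface of genus at least $2$, and a quasi-Fuchsian group is a quasiconformal conjugate of a torsion-free cocompact Fuchsian group. Rao \cite{Rao} showed that a quasi-Fuchsian group of genus $2$ has finite index subgroups which, after arbitrarily small quasiconformal deformations, lie in a given cocompact Kleinian group. We remove both the restriction on the genus and the cocompactness.

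\begin{thm}\label{main}
Let $\Gamma$ be a quasi-Fuchsian group of any genus and let $G$ be a Kleinian group of finite covolume. For every $M>1$ there are a finite index subgroup $F<\Gamma$ and an $M$-quasiconformal homeomorphism $f$ of $\hat\C$ such that $H=fFf^{-1}$ is contained in $G$. Moreover, $f$ can be chosen uniformly as close to the identity as we wish.
\end{thm}

We deduce this from a statement about general Lie groups. The following notion is due to Bowen \cite{Bow09}, in slightly different words.

\begin{defn}\label{approx}
Let $\GG$ be a Lie group, $G<\GG$ a lattice and $\rho:\Gamma\to\GG$ a homomorphism. For a finite set $\Sigma\subset\Gamma$ and a neighborhood $U$ of $1\in\GG$, a \emph{$(\Sigma,U)$-perturbation} of $\rho$ is a map $\phi:\Gamma\to\GG$ with $\phi(1)=1$ and
\[
\phi(\gamma)^{-1}\phi(\gamma s)\in\rho(s)U\qquad(\gamma\in\Gamma,\ s\in\Sigma).
\]
It is \emph{$G$-periodic} if there is a finite index subgroup $F<\Gamma$ with $\phi(F)\subset G$ and $\phi(\gamma_0\gamma)=\phi(\gamma_0)\phi(\gamma)$ for all $\gamma_0\in F$, $\gamma\in\Gamma$. We call $\rho$ \emph{approximable in $G$} if it has a $G$-periodic $(\Sigma,U)$-perturbation for all $\Sigma$ and $U$.
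\end{defn}

\begin{thm}\label{general}
Let $\Gamma$ be a surface group, $\GG$ a connected Lie group with Lie algebra $\g$, and $\rho:\Gamma\to\GG$ a homomorphism such that
\begin{equation}\label{hyp}
\rho([\Gamma,\Gamma])\text{ fixes no nonzero vector in the coadjoint representation }\g^*.
\end{equation}
\begin{enumerate}
\item The homomorphism $\rho$ is approximable in every cocompact lattice of $\GG$.
\item If $\GG=\SO^+(d,1)$ with $d\ge3$, and $\rho$ is faithful and convex cocompact, then $\rho$ is approximable in every lattice of $\GG$.
\end{enumerate}
\end{thm}

For semisimple $\GG$, condition \eqref{hyp} says that $\rho([\Gamma,\Gamma])$ has discrete centralizer. Here is the consequence in higher rank.

\begin{cor}\label{higher}
\begin{enumerate}
\item Every cocompact lattice in $\PSL(n,\R)$, $n\ge 3$, contains a Hitchin surface subgroup.
\item Let $\GG$ be a nontrivial connected semisimple Lie group with trivial center and no compact factor. Every cocompact lattice in $\GG$ contains a surface subgroup which is Anosov with respect to a minimal parabolic subgroup.
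\end{enumerate}
\end{cor}

Condition \eqref{hyp} cannot simply be dropped.

\begin{prop}\label{counter}
There are a cocompact lattice $G<\SU(2,1)$ and a convex cocompact surface group $\Gamma<\SU(2,1)$ whose inclusion is not approximable in $G$.
\end{prop}

\noindent\textbf{Related Results.}

Kahn and Markovi\'c constructed nearly Fuchsian surface subgroups of cocompact Kleinian groups \cite{KM12} and proved the Ehrenpreis conjecture \cite{KM15}; Luo \cite{Luo} has made the latter effective. Kahn and Wright \cite{KW21} constructed nearly Fuchsian surface subgroups in the cusped case. Rao's theorem is the closest predecessor of Theorem~\ref{main}.

Surface subgroups of cocompact lattices were found by Hamenst\"adt \cite{Ham15} and Kahn--Rao \cite{KR} in rank one, and by Kahn--Labourie--Mozes \cite{KLM} in higher rank under a flip assumption which fails for $\SL(n,\R)$. The recent preprint \cite{Gen} constructs non-Hitchin surface subgroups in all cocompact lattices of $\PSL(n,\R)$ for $n>3$. Its Question~1.2 asks about $n=3$ and about Hitchin subgroups. Corollary~\ref{higher} answers both parts.

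Bowen \cite{Bow09} proved that every homomorphism of a finitely generated free group is approximable in every cocompact lattice, and he treated convex cocompact free groups in nonuniform lattices of $\SO(d,1)$. He left open whether surface groups behave in the same way. Theorem~\ref{general} and Proposition~\ref{counter} show that they do under \eqref{hyp}, and that they do not in general.

\medskip
\noindent\textbf{Motivation.}

The introduction of \cite{Rao} proposes three extensions of its main theorem: to higher genus, to finite covolume, and to higher rank. The results above address all three. As in \cite{Rao}, control of the quasiconformal constant also controls Hausdorff dimension. The following is \cite[Theorem 1.2]{Rao} when $G$ is cocompact.

\begin{cor}\label{dim}
For every Kleinian group $G$ of finite covolume, the Hausdorff dimensions of the limit sets of quasi-Fuchsian subgroups of $G$ are dense in $[1,2]$.
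\end{cor}

\noindent\textbf{Sketch of the Proof.}

We look for a finite cover of the surface with vertices labeled by points of $G\backslash\GG$, such that crossing an edge $s$ multiplies the label by approximately $\rho(s)$. There are three steps.

(1) After passing to a finite cover, we cut the surface into nine subsurfaces of positive genus and one polygon with sides $c_1,\dots,c_9$. By \eqref{hyp}, we can deform $\rho$ at random so that the images of $c_1,\dots,c_8$ are independent. Together with Haar measure, this gives weights on labeled faces which agree along edges.

(2) Gluing faces according to these weights would produce branch points. Instead we first build a finite cover of each of the nine subsurfaces, which is possible since their groups are free. Joining these covers without branching amounts to finding a probability measure with prescribed marginals around a cycle. The independence in (1) gives an explicit solution.

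(3) A periodic perturbation is turned into a quasiconformal conjugacy by a partition of unity.

The use of weights and their rational approximation, and the treatment of whole cusp excursions as single pieces, come from \cite{Bow09}. The idea that prescribed boundary curves can be glued up once their local statistics are sufficiently random is in the spirit of the thin fatgraph theorem of Calegari and Walker \cite{CW15}. The new ingredient is the use of independent deformations to remove the branching.

\medskip
\noindent\textbf{Organization.}

Section~\ref{S2} sets up the decomposition and the random deformation. Section~\ref{S3} contains three elementary lemmas, and Section~\ref{S4} proves the gluing theorem. Section~\ref{S5} constructs the weights and proves Theorem~\ref{general}. Section~\ref{S6} constructs the quasiconformal map. The remaining proofs are in Section~\ref{S7}.

\section{Decompositions and random deformations}\label{S2}

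In Definition~\ref{approx} it is enough to consider one finite generating set $\Sigma$ and all $U$. We may also pass to finite index subgroups.

\begin{lem}\label{index}
If the restriction of $\rho$ to a finite index subgroup $\Gamma'<\Gamma$ is approximable in $G$, then so is $\rho$.
\end{lem}

\begin{proof}
Choose a set $T\ni1$ of representatives for $\Gamma'\backslash\Gamma$. Extend a $G$-periodic perturbation $\phi$ of $\rho|_{\Gamma'}$ by $\phi(\gamma t)=\phi(\gamma)\rho(t)$ for $\gamma\in\Gamma'$, $t\in T$. The extension is $G$-periodic. If $ts=\gamma't'$ with $\gamma'\in\Gamma'$ and $t'\in T$, then
\[
\phi(\gamma t)^{-1}\phi(\gamma ts)=\rho(t)^{-1}\,\phi(\gamma)^{-1}\phi(\gamma\gamma')\,\rho(t').
\]
Only finitely many $\gamma'$ occur for $s\in\Sigma$. So this is uniformly close to $\rho(s)$ when the perturbation of $\rho|_{\Gamma'}$ is fine enough.
\end{proof}

A \emph{decomposition into $n$ blocks} of a surface group is a presentation
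\begin{equation}\label{pres}
\Gamma=(\Gamma_1*\dots*\Gamma_n)/\langle\!\langle c_1\cdots c_n\rangle\!\rangle,
\qquad c_i=\prod_{j=1}^{g_i}[a_{ij},b_{ij}],
\end{equation}
where $g_i\ge1$ and $\Gamma_i$ is free on the $a_{ij},b_{ij}$.

In $\HH^d$ we fix a base point $o$. For $\xi\in\partial\HH^d$, let $b_\xi$ be the Busemann function which vanishes at $o$ and decreases towards $\xi$. Put $I_1=\{1,2,3,4\}$ and $I_2=\{5,6,7,8\}$.

\begin{lem}\label{blocks}
Assume \eqref{hyp}. Some finite index subgroup of $\Gamma$ has a decomposition into nine blocks such that no $\rho(\Gamma_i)$ fixes a nonzero vector of $\g^*$. In case (2) of Theorem~\ref{general} we can also arrange that for each $\xi\in\partial\HH^d$ there is $I\in\{I_1,I_2\}$ with
\begin{equation}\label{sep}
b_\xi\big(\rho(c_i^{\pm1})o\big)\ge3\quad\text{for all }i\in I.
\end{equation}
\end{lem}

\begin{proof}
View the surface as a torus $\R^2/\Z^2$ in which a small disc has been replaced by a surface with one boundary component. Covers of the torus induce covers of the surface. The cover induced by $\R^2$ has a fundamental group containing $[\Gamma,\Gamma]$. It is exhausted by subsurfaces $Q_k$ lying over $k\times k$ squares, each with one boundary component. The subspaces of $\g^*$ fixed by $\rho(\pi_1Q_k)$ decrease and have zero intersection, so one of them is zero.

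For this $k$, the cover induced by $\R^2/(9k\Z\times k\Z)$ contains nine disjoint copies of a slightly shrunken $Q_k$. Their complement is a torus with nine holes. Enlarge the ninth copy to absorb the remaining handle. We obtain \eqref{pres}, where each $\Gamma_i$ contains a conjugate of $\pi_1Q_k$. This proves the first claim.

For the second, let $p=c_1\cdots c_4$ and $q=c_5\cdots c_8$. Conjugating $\Gamma_i$ by $p^N$ for $i\in I_1$ and by $q^N$ for $i\in I_2$ is a product of Dehn twists, so it gives another such decomposition. Write $p^\pm,q^\pm$ for the attracting and repelling points of $\rho(p),\rho(q)$. The elements $c_1,\dots,c_8$ freely generate a free group. Hence $p^+\ne q^+$ and $\rho(c_i^{\pm1})p^-\ne p^-$. It follows that $\rho(p^Nc_i^{\pm1}p^{-N})o\to p^+$ for $i\in I_1$. In the same way, the points for $i\in I_2$ tend to $q^+$.

As $x\in\HH^d$ tends to a boundary point $\zeta$, we have $b_\xi(x)\to+\infty$ uniformly for $\xi$ outside a neighborhood of $\zeta$. Taking disjoint neighborhoods of $p^+$ and $q^+$ gives \eqref{sep} for large $N$.
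\end{proof}

\begin{lem}\label{noise}
Let $\Gamma$ have a decomposition as in Lemma~\ref{blocks}, and let $\mathcal U$ be a neighborhood of $\rho$ in $\Hom(\Gamma,\GG)$. There is a random homomorphism $\rho'$, with values in a compact subset of $\mathcal U$, such that the elements
\[
h_i=\rho'(c_i),\qquad 1\le i\le 8,
\]
are independent and have continuous compactly supported densities with respect to Haar measure.
\end{lem}

\begin{proof}
Consider the map $\Hom(\Gamma_i,\GG)=\GG^{2g_i}\to\GG$ which evaluates at $c_i$. The annihilator of the image of its derivative at $\rho|_{\Gamma_i}$ is the space of $\rho(\Gamma_i)$-fixed vectors in $\g^*$; see Goldman \cite[\S3.7]{Gol84}. We recall the reason. Varying $a=a_{i1}$ and $b=b_{i1}$ gives the images of the operators $1-aba^{-1}$ and $(1-[a,b]a^{-1})a$ on $\g$. A covector which kills both is fixed by $aba^{-1}$ and $[a,b]a^{-1}$, and these generate $\langle a,b\rangle$. One then repeats the argument with the next pair of generators.

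So each of the nine maps is a submersion at $\rho|_{\Gamma_i}$, and has a smooth local section through that point. Choose $h_1,\dots,h_8$ independently, with continuous densities supported very near $\rho(c_1),\dots,\rho(c_8)$. Put $h_9=(h_1\cdots h_8)^{-1}$, and define $\rho'|_{\Gamma_i}$ by applying the $i$-th section to $h_i$.
\end{proof}

\section{Couplings, covers and cones}\label{S3}

\subsection{Couplings around a cycle}

A \emph{coupling} of two probability measures is a measure on the product space having them as marginals. Consistent couplings around a cycle need not come from a joint distribution. They do if three of them are close to independent in the following sense.

\begin{defn}\label{loose}
A coupling $\nu$ of probability measures $\mu,\mu'$ on countable sets $Z,Z'$ is \emph{loose} if there are $A\subset Z$ and $A'\subset Z'$ with $\mu(A),\mu'(A')\ge\frac{19}{20}$ such that
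\[
\nu(z,z')\ge\tfrac{19}{20}\,\mu(z)\mu'(z')\quad\text{whenever }z\in A\text{ or }z'\in A'.
\]
\end{defn}

In particular, a point mass is loose.

\begin{lem}\label{cycle}
For $i\in\Z/n\Z$, let $\mu_i$ be a probability measure on a finite set $Z_i$, and let $\nu_i$ be a coupling of $\mu_i$ and $\mu_{i+1}$. If at least three of the $\nu_i$ are loose, then some probability measure on $\prod_iZ_i$ has marginal $\nu_i$ on $Z_i\times Z_{i+1}$ for every $i$.
\end{lem}

\begin{proof}
Three loose couplings cut the cycle into three arcs of consecutive indices. For the $j$-th arc, $j\in\Z/3\Z$, let $m_j$ be the law of the Markov chain along the arc determined by the couplings inside it. Let $Y_j$ be the support of $m_j$.

The loose coupling between the arcs $j$ and $j+1$ has a density with respect to the product of its marginals. Regard this density as a function $f_{j,j+1}$ on $Y_j\times Y_{j+1}$, through the last coordinate of $Y_j$ and the first coordinate of $Y_{j+1}$. It has mean $1$ in each variable separately.

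Intersecting the two sets from Definition~\ref{loose} which concern $Y_j$, we get $E_j\subset Y_j$ with $e_j:=m_j(E_j)\ge\frac9{10}$. We have $f_{j,j+1}\ge\frac{19}{20}$ whenever one of its arguments lies in the corresponding set $E_j$ or $E_{j+1}$. Let $r_j=\mathbf 1_{E_j}/e_j$, and define on $Y_1\times Y_2\times Y_3$
\[
\Psi=f_{12}r_3+f_{23}r_1+f_{31}r_2-r_1r_2-r_2r_3-r_3r_1+r_1r_2r_3 .
\]
Integrating over $Y_3$ gives
\[
f_{12}+r_1+r_2-r_1r_2-r_2-r_1+r_1r_2=f_{12},
\]
and similarly for the other two variables. So $\Psi\cdot m_1\otimes m_2\otimes m_3$ has all the required marginals. It remains to check that $\Psi\ge0$.

If at least two of the $r_j$ vanish at a point, the negative terms vanish there. If only one vanishes, say $r_1$, then
\[
\Psi/(r_2r_3)=f_{12}e_2+f_{31}e_3-1\ge2\cdot\tfrac{19}{20}\cdot\tfrac9{10}-1>0 .
\]
If none vanishes, then
\begin{align*}
\Psi/(r_1r_2r_3)&=f_{12}e_1e_2+f_{23}e_2e_3+f_{31}e_3e_1-(e_1+e_2+e_3)+1\\
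&\ge3\cdot\tfrac{19}{20}\cdot\tfrac{81}{100}-2>0 .\qedhere
\end{align*}
\end{proof}

\subsection{Extending covers from the boundary}

The next lemma is a standard fact about surfaces of positive genus; compare \cite{Neu01}. All actions on finite sets are right actions.

\begin{lem}\label{extend}
Let $\Gamma_0$ be free on $a_1,b_1,\dots,a_g,b_g$ with $g\ge1$, and let $c=\prod_j[a_j,b_j]$. Let $K_0$ be a finite $\Gamma_0$-set, $K$ a finite set, and $\pi:K\to K_0$ a map for which $|\pi^{-1}(k)|$ is constant on each $\Gamma_0$-orbit. Let $\tau$ be a permutation of $K$ with $\pi(z\tau)=\pi(z)c$. Then $\Gamma_0$ acts on $K\times\{0,1\}$ so that $(z,t)\mapsto\pi(z)$ is equivariant and $c$ acts as $\tau\times\mathrm{id}$.
\end{lem}

\begin{proof}
Write $\Gamma_0=\pi_1R$, where $R$ has genus $g$ and one boundary loop $c$ through the base point. Then $K_0$ is the fiber of a finite cover $R'\to R$, and $\tau\times\mathrm{id}$ defines a cover of $\partial R'$. We must extend this cover over each component of $R'$.

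Each component has positive genus, by the Riemann--Hurwitz formula applied after capping off the boundary. Over its boundary, the given cover has constant degree and consists of two copies of one cover. So all boundary monodromies are even permutations, and so is their product. Every even permutation is a commutator in the symmetric group \cite{Ore51}. Assigning the two entries of such a commutator to one handle, and the identity to all other handles, gives the extension.
\end{proof}

\subsection{Convex cones}

For the cusps we need the following observation from \cite{Bow09}.

\begin{lem}\label{cone}
Suppose $u=\sum_jt_ju_j$ converges in $\R^N$, where all $t_j>0$. Then $u$ is a finite nonnegative combination of the $u_j$.
\end{lem}

\begin{proof}
We may assume that the $u_j$ span $\R^N$. If $u$ is not in the convex cone which they generate, there is a linear form $\lambda\ne0$ with $\lambda(u_j)\ge0$ for all $j$ and $\lambda(u)\le0$. This forces $\lambda(u_j)=0$ for all $j$, a contradiction.
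\end{proof}

\section{Matching tiles}\label{S4}

A decomposition \eqref{pres} gives a cell structure on the surface $S$ with one vertex. The set of oriented edges is $\Sigma=\{a_{ij},b_{ij},c_i\}$. There is a face $P_0$ with boundary word $c_1\cdots c_n$, and for $1\le i\le n$ a face $P_i$ with boundary word $\prod_j[a_{ij},b_{ij}]\,c_i^{-1}$. The universal cover has vertex set $\Gamma$, with an edge from $\gamma$ to $\gamma s$ for each $s\in\Sigma$.

Let $V$ be a countable set of labels. A \emph{tile} is one of the faces with a label at each corner. A side of a tile has a \emph{type} $(s,v,v')$, where $s$ is the edge and $v,v'$ are the labels at its initial and terminal points. A \emph{weight} is a nonnegative summable function $w$ on tiles. It is \emph{balanced} if, for every type $(s,v,v')$, the tiles which present this type on one side of $s$ have the same total weight as those which present it on the other side. A label \emph{occurs} in $w$ if it appears on a tile in $\supp w$.

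A nonzero balanced weight gives the same total mass to each face, and we normalize this mass to be $1$. Its restriction to $P_0$ is then the law of a random sequence $(v_i)_{i\in\Z/n\Z}$, where the side $c_i$ has type $(c_i,v_{i-1},v_i)$. We say that the corner $i$ is \emph{loose at $v$} if $\Pr(v_i=v)>0$ and the conditional law of $(v_{i-1},v_{i+1})$ given $v_i=v$ is loose.

\begin{thm}\label{glue}
Let $w$ be a nonzero balanced weight with finite support. Suppose that at each label occurring in $w$, at least three corners are loose. Then there is a finite unbranched cover of $S$, possibly disconnected, with a labeling of its vertices such that every face is a tile in $\supp w$. Every label occurring in $w$ is used.
\end{thm}

\begin{proof}
\emph{Step 1: covers of the blocks.} Fix $i\ge1$. Identifying the pairs of sides $a_{ij}$ and $b_{ij}$ of $P_i$ gives a surface $R_i$ with group $\Gamma_i$. Its only vertex lies on the boundary.

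The balance equations for the edges $a_{ij},b_{ij}$ involve only $P_i$-tiles. They are homogeneous with integer coefficients. So the restriction of $w$ to $P_i$ is a finite sum $\sum_\alpha t_\alpha w_\alpha$, where $t_\alpha>0$ and the $w_\alpha$ are nonnegative integer solutions. For each $\alpha$, take tiles with multiplicities $w_\alpha$, and for each edge $a_{ij},b_{ij}$ pair up opposite sides of equal type. The result is a labeled cover of $R_i$. It is unbranched because the link of the vertex of $R_i$ is an interval.

Let $K_i$ be the vertex set of the disjoint union of these covers, with its $\Gamma_i$-action and labeling $\ell$. Give mass $t_\alpha$ to each vertex of the $\alpha$-th cover. This defines a $\Gamma_i$-invariant probability measure $\mu_i$ on $K_i$. By balance along $c_i$,
\begin{equation}\label{edge}
\text{the law of }(\ell(k),\ell(kc_i))\text{ under }\mu_i\text{ is the law of }(v_{i-1},v_i).
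\end{equation}
Since $\mu_i$ is invariant, all the $v_i$ have the same law $m$, and $m$ is also the law of $\ell$ under every $\mu_i$.

\emph{Step 2: polygons and stars.} Choose a random $u=(u_1,\dots,u_n)\in\prod_iK_i$ as follows. First sample $(v_i)$. Then choose the $u_i$ independently, according to $\mu_i$ conditioned on $(\ell(u_i),\ell(u_ic_i))=(v_{i-1},v_i)$. Call the law of $u$ the \emph{polygon measure} $p$. By \eqref{edge}, both $u_i$ and $u_ic_i$ have law $\mu_i$.

Fix $v$ with $m(v)>0$. Let $\mu_i^v$ be $\mu_i$ conditioned on $\ell=v$, and let $\nu_i^v$ be the law of $(u_ic_i,u_{i+1})$ given $v_i=v$. This is a coupling of $\mu_i^v$ and $\mu_{i+1}^v$. Writing $a=\ell(kc_i^{-1})$ and $b=\ell(k'c_{i+1})$, we have
\[
\frac{\nu_i^v(k,k')}{\mu_i^v(k)\,\mu^v_{i+1}(k')}
=\frac{\Pr(v_{i-1}=a,\ v_{i+1}=b\mid v_i=v)}{\Pr(v_{i-1}=a\mid v_i=v)\,\Pr(v_{i+1}=b\mid v_i=v)} .
\]
By \eqref{edge}, $a$ and $b$ have under $\mu_i^v$ and $\mu_{i+1}^v$ the two laws appearing in the denominator. Hence $\nu_i^v$ is loose whenever the corner $i$ is loose at $v$.

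Apply Lemma~\ref{cycle} for each $v$ and average with respect to $m$. We obtain a \emph{star measure} $q$ on $\prod_iK_i$. It is supported on tuples $z$ whose coordinates all have the same label, and it satisfies:
\begin{enumerate}
\item[(a)] for all $i\in\Z/n\Z$, $k\in K_i$ and $k'\in K_{i+1}$,
\[
p\{u:u_ic_i=k,\ u_{i+1}=k'\}=q\{z:z_i=k,\ z_{i+1}=k'\};
\]
\item[(b)] for each $i$, the function $k\mapsto q\{z:z_i=k\}$ is constant on $\Gamma_i$-orbits.
\end{enumerate}

\emph{Step 3: gluing polygons to stars.} Conditions (a) and (b) are finitely many homogeneous linear equations with integer coefficients. So they have a nonnegative integer solution with the same support as $(p,q)$. Take a finite set $T$ of polygons and a finite set $K$ of stars with these multiplicities. Write $u_i(t)$ for the coordinates of $t\in T$, and $\pi_i(z)$ for those of $z\in K$.

By (a), there are bijections $\beta_i:T\to K$, $i\in\Z/n\Z$, with
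\[
\pi_i(\beta_it)=u_i(t)c_i,\qquad \pi_{i+1}(\beta_it)=u_{i+1}(t).
\]
Define a permutation $\tau_i$ of $K$ by $(\beta_{i-1}t)\tau_i=\beta_it$. Then
\[
\tau_1\tau_2\cdots\tau_n=1,\qquad \pi_i(z\tau_i)=\pi_i(z)c_i .
\]

\emph{Step 4: filling in the blocks.} By (b) and Lemma~\ref{extend}, each $\Gamma_i$ acts on $K\times\{0,1\}$, covering its action on $K_i$, with $c_i$ acting as $\tau_i\times\mathrm{id}$. Since $\tau_1\cdots\tau_n=1$, these actions define an action of $\Gamma$, and hence a finite cover of $S$.

Label the vertices over $z\in K$ by the common label of the $\pi_i(z)$. For $i\ge1$, a face over $P_i$ has the labels of a tile used in Step 1. A face over $P_0$ has corners over $\beta_0t,\dots,\beta_{n-1}t$ for some $t\in T$, so it has the labels of the tile from which $u(t)$ was sampled. All these tiles lie in $\supp w$. Finally, a label occurring in $w$ appears in some $K_i$, so it has positive $m$-measure and is the label of a star in $K$.
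\end{proof}

\section{Weights from the lattice}\label{S5}

We now prove Theorem~\ref{general}. By Lemmas~\ref{index} and~\ref{blocks}, we may assume that $\Gamma$ itself has a decomposition into nine blocks as in Lemma~\ref{blocks}. Let $\Sigma$ be the set of edges, and let $U$ be an open neighborhood of $1$. Since $\GG$ has a lattice, it is unimodular, and $X=G\backslash\GG$ carries a probability measure invariant under right multiplication.

\begin{prop}\label{weights}
There are a weight $w$ satisfying the hypotheses of Theorem~\ref{glue}, a point $\bar x_v\in X$ for each label $v$, and an element $\theta(s,v,v')\in\rho(s)U$ for each type of side appearing in $\supp w$, such that:
\begin{enumerate}
\item $\bar x_v\,\theta(s,v,v')=\bar x_{v'}$;
\item the product of the elements $\theta^{\pm1}$ around each tile in $\supp w$ is $1$;
\item some label $v_*$ occurring in $w$ has $\bar x_{v_*}=G\cdot1$.
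\end{enumerate}
\end{prop}

The proof occupies the next three subsections. The cocompact case is complete after the first two.

\subsection{A random labeling}

If $X$ is compact, put $X_0=X$. Otherwise we are in case (2) of Theorem~\ref{general}, and we make the following preparations.

Choose a $G$-invariant family of disjoint closed horoballs in $\HH^d$, not containing $o$, whose complement is relatively compact modulo $G$. Let $\hgt$ be the distance to this complement, and put $\hgt(Gg)=\hgt(go)$. Convex cocompactness is an open condition. So there are $L>0$ and a neighborhood $\mathcal U_0$ of $\rho$ such that every $\rho'\in\mathcal U_0$ is faithful and convex cocompact, and
\[
d\big(\rho'(c_i^{\pm1})o,\rho(c_i^{\pm1})o\big)\le1,\qquad d\big(\rho'(\gamma)o,\rho'(\gamma')o\big)\le L
\]
for all $i$ and all vertices $\gamma,\gamma'$ of a common face. Put $X_0=\{\hgt\le L+2\}$.

In both cases $X_0$ is compact. Hence there is a neighborhood $W$ of $1$ such that $xg=x$, with $x\in X_0$ and $g\in W$, implies $g=1$. Shrink $U$ so that $\rho(s)UU^{-1}\rho(s)^{-1}\subset W$ for $s\in\Sigma$. Let $\rho'$ be given by Lemma~\ref{noise}, for a neighborhood on which $\rho'(s)\in\rho(s)U$ for all $s\in\Sigma$. In the noncompact case we take this neighborhood inside $\mathcal U_0$.

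Next choose a symmetric, open, relatively compact neighborhood $B$ of $1$ which is so small that:
\begin{enumerate}
\item[(B1)] $B\rho'(s)B\subset\rho(s)U$ for all $s\in\Sigma$ and all values of $\rho'$;
\item[(B2)] if $\psi$ is the density of one of $h_1^{\pm1},\dots,h_8^{\pm1}$, then $\psi_B(g):=\inf_{y\in B}\psi(y^{-1}g)$ has integral at least $\frac{399}{400}$;
\item[(B3)] in the noncompact case, $d(o,yo)\le1$ and $d(yh_i^{\pm1}o,\rho(c_i^{\pm1})o)\le2$ for all $y\in B$, $i\le8$ and all values of $\rho'$.
\end{enumerate}
This is possible because $\rho'$ ranges over a compact set and the densities are continuous with compact support.

Take a locally finite cover of $X$ by sets $\bar x_vB$, the first of which has $\bar x_{v_*}=G\cdot1$. Making these sets disjoint in order gives a Borel partition into cells $C_v\subset\bar x_vB$. We ignore null cells. For $x\in C_v$ write $x=\bar x_v\,y(x)$, with $y(x)\in B$ a Borel function of $x$. Call $v$ \emph{low} if $\bar x_v\in X_0$, and \emph{high} otherwise. There are finitely many low labels, and $v_*$ is one of them.

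Choose $x\in X$ according to the invariant measure, independently of $\rho'$. For $\gamma\in\Gamma$ put $x_\gamma=x\rho'(\gamma)$, and let $\omega(\gamma)$ be the label of the cell containing $x_\gamma$. To the edge from $\gamma$ to $\gamma s$ assign
\[
\theta_{\gamma,s}=y(x_\gamma)\,\rho'(s)\,y(x_{\gamma s})^{-1}\in\rho(s)U .
\]
Then $\bar x_{\omega(\gamma)}\theta_{\gamma,s}=\bar x_{\omega(\gamma s)}$, and the product around every face is $1$. Since $G$ is countable, $\theta_{\gamma,s}$ takes countably many values. If both ends of the edge are low, then $\theta_{\gamma,s}$ is determined by the type of the edge. Indeed, two possible values $\theta,\theta'$ give an element $\theta\theta'^{-1}\in W$ which fixes $\bar x_{\omega(\gamma)}\in X_0$.

For each $\gamma$, the pair $(x_\gamma,\rho')$ has the same law as $(x,\rho')$. So the law of $(\omega,\theta)$ is invariant under left translation by $\Gamma$. Assign to each tile the probability that it appears on a fixed lift of its face. This weight $w_0$ is balanced, since both sides of the equation for $(s,v,v')$ equal $\Pr(\omega(1)=v,\ \omega(s)=v')$.

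\subsection{Loose corners}

\begin{lem}\label{corners}
For $w_0$, the corners $1,\dots,7$ are loose at every label.
\end{lem}

\begin{proof}
Let $1\le i\le7$ and $x'=x_{c_1\cdots c_i}$. Then $x',h_i,h_{i+1}$ are independent. The labels $v_{i-1},v_i,v_{i+1}$ are those of $x'h_i^{-1}$, $x'$ and $x'h_{i+1}$. Condition on $v_i=v$ and write $x'=\bar x_vy$. Given $y$, the labels $v_{i-1}$ and $v_{i+1}$ are independent, with laws $\alpha_y$ and $\beta_y$. Let $\alpha,\beta$ be the averages of these laws over $y$.

If $\psi$ is the density of $h_i^{-1}$, then $yh_i^{-1}$ has density $\psi(y^{-1}\,\cdot)\ge\psi_B$. By (B2), there is therefore a measure $\alpha_-$ of mass at least $\frac{399}{400}$ with $\alpha_y\ge\alpha_-$ for all $y$. Put $A=\{a:\alpha_-(a)\ge\frac{19}{20}\alpha(a)\}$. Then
\[
\tfrac1{20}\,\alpha(A^c)\le\sum_a\big(\alpha(a)-\alpha_-(a)\big)\le\tfrac1{400},
\]
so $\alpha(A)\ge\frac{19}{20}$. For $a\in A$ and any $b$, the conditional probability of $(a,b)$ is
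\[
\mathbb E\,[\alpha_y(a)\beta_y(b)]\ge\alpha_-(a)\beta(b)\ge\tfrac{19}{20}\,\alpha(a)\beta(b).
\]
The same argument applies with the two sides exchanged.
\end{proof}

If $X$ is compact, all labels are low, and $w=w_0$ proves Proposition~\ref{weights}.

\subsection{Cusps}

Now suppose that $X$ is not compact. We must make the support finite while keeping three loose corners at each label.

\begin{lem}\label{down}
For each low label $v$, there are three corners $i\in\{1,\dots,7\}$ such that $v_i=v$ forces $v_{i-1}$ and $v_{i+1}$ to be low.
\end{lem}

\begin{proof}
Write $\bar x_v=Gg$. If $go$ lies in one of our horoballs, with center $g\xi$, choose $I$ as in \eqref{sep}. Otherwise take $I=I_1$. Let $y\in B$ and $h=h_j^{\pm1}$ with $j\in I$.

The point $gyho$ is within $L+1$ of $go$. So its height is at most $L+1$, unless it lies in the same horoball as $go$. In that case \eqref{sep} and (B3) give
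\[
\hgt(gyho)=\hgt(go)-b_\xi(yho)\le(L+2)-1 .
\]
Thus $\hgt(\bar x_vyh)\le L+1$ in all cases, and by (B3) the label of $\bar x_vyh$ is low. The three corners $i$ with $i,i+1\in I$ have the required property.
\end{proof}

Join two high vertices of the universal cover if they lie on a common face, and call the resulting components \emph{clusters}.

\begin{lem}\label{finite}
Almost surely, all clusters are finite.
\end{lem}

\begin{proof}
Write $x=Gg$. A high vertex $\gamma$ satisfies $\hgt(g\rho'(\gamma)o)>L+1$. By the choice of $L$, the points $g\rho'(\gamma)o$ for $\gamma$ in one cluster all lie in one horoball. If the cluster is infinite, the center of this horoball belongs to $g\Lambda$, where $\Lambda$ is the limit set of $\rho'(\Gamma)$.

The group $\rho'(\Gamma)$ is convex cocompact, and it is not cocompact because $d\ge3$. So $\Lambda$ has Lebesgue measure zero, by Ahlfors' theorem. There are countably many centers, so for each $\rho'$ the set of such $g$ is null.
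\end{proof}

The \emph{patch} of a cluster is the union of the faces which meet it, decorated with $\omega$ on vertices and $\theta$ on edges. The high vertices of the patch are exactly those of the cluster. There are countably many possible patches.

Replace the label of each high vertex $\gamma$ by its whole patch, translated by $\gamma^{-1}$. Keep the associated point $\bar x_v$, and keep the low labels unchanged. A new high label determines all the tiles around its vertex, with their new labels, and also $\theta$ on their sides. So $\theta$ is now a function of the type for every edge, and (1) and (2) of Proposition~\ref{weights} hold for all tiles of positive probability.

The new labeling still has an invariant law, so it gives a balanced weight $w_1$. We can write
\[
w_1=w_{\mathrm{low}}+\sum_Zt_Zw_Z .
\]
Here $w_{\mathrm{low}}$ is the restriction of $w_1$ to tiles with only low labels, and $Z$ runs over the translation classes of patches which have positive probability. The number $t_Z$ is the probability that a fixed representative of $Z$ appears as a patch, and $w_Z$ counts the tiles of $Z$. This formula holds because a tile with a high label determines both $Z$ and its own position in $Z$. Each $w_Z$ satisfies the balance equation for every type involving a high label, since both faces adjacent to an edge with a high end belong to the patch.

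Let $\Phi$ be the linear map which records the following finitely many numbers for a weight:
\begin{itemize}
\item for each type with two low labels, its total weight on each of the two sides of the edge;
\item for each $i$ and each triple of low labels, the total weight of the $P_0$-tiles on which $(v_{i-1},v_i,v_{i+1})$ is this triple.
\end{itemize}
By Lemma~\ref{cone}, there are $t'_Z\ge0$, with only finitely many nonzero, such that
\[
w=w_{\mathrm{low}}+\sum_Zt'_Zw_Z\quad\text{satisfies}\quad\Phi(w)=\Phi(w_1).
\]
The weight $w$ is balanced, and its support is a finite subset of $\supp w_1$.

Let $v$ be low, and let $i$ be one of the three corners given by Lemma~\ref{down}. All tiles of $\supp w_1$ with $v_i=v$ have low $v_{i\pm1}$. Hence $\Phi(w)=\Phi(w_1)$ shows that $v$ occurs in $w$ at this corner, and that the conditional law of $(v_{i-1},v_{i+1})$ is the same for $w$ as for $w_0$. It is loose by Lemma~\ref{corners}. In particular $v_*$ occurs in $w$.

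A high label which occurs in $w$ occurs at every corner, since its patch contains all faces around the vertex. Each of its conditional laws is a point mass, and so is loose. This finishes the proof of Proposition~\ref{weights}.\qed

\subsection{Proof of Theorem \ref{general}}

Apply Theorem~\ref{glue} to the weight of Proposition~\ref{weights}. Take the component of the cover through a vertex labeled $v_*$, and let $F<\Gamma$ be its fundamental group based at that vertex. We get an $F$-invariant labeling $\ell$ of $\Gamma$ with $\ell(1)=v_*$, in which every face is a tile in $\supp w$.

The universal cover is simply connected. So by property (2) there is a unique map $\phi:\Gamma\to\GG$ with
\[
\phi(1)=1,\qquad\phi(\gamma s)=\phi(\gamma)\,\theta\big(s,\ell(\gamma),\ell(\gamma s)\big)\quad(s\in\Sigma).
\]
It is a $(\Sigma,U)$-perturbation of $\rho$. The invariance of $\ell$ gives $\phi(\gamma_0\gamma)=\phi(\gamma_0)\phi(\gamma)$ for $\gamma_0\in F$. Properties (1) and (3) give $G\phi(\gamma)=\bar x_{\ell(\gamma)}$ for all $\gamma$, and hence $\phi(F)\subset G$.\qed

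\section{From perturbations to quasiconformal maps}\label{S6}

\begin{prop}\label{qc}
Let $\Gamma<\SO^+(d,1)$ be a convex cocompact surface group, $d\ge2$, and let $0<\kappa<1$. There are $\Sigma$ and $U$ with the following property. Suppose that $\phi$ is a $(\Sigma,U)$-perturbation of the inclusion which is $G$-periodic with respect to $F<\Gamma$. Then there is a diffeomorphism $f$ of $\HH^d$ such that
\[
f\circ\gamma=\phi(\gamma)\circ f\quad(\gamma\in F),\qquad(1-\kappa)|v|\le|df(v)|\le(1+\kappa)|v| .
\]
If $d=3$, the boundary map of $f$ is $\frac{1+\kappa}{1-\kappa}$-quasiconformal, and it tends uniformly to the identity as $U$ shrinks.
\end{prop}

\begin{proof}
Use the ball model. Let $\Omega$ be the domain of discontinuity of $\Gamma$, and put $Y=\HH^d\cup\Omega$. The group $\Gamma$ acts properly and cocompactly on this manifold with boundary. Choose a smooth compactly supported $\chi\ge0$ on $Y$ with $\sum_\gamma\chi(\gamma^{-1}p)=1$. Let $D$ be a compact neighborhood of $\supp\chi$, and let $\Sigma$ be a finite generating set containing every $\gamma$ with $\gamma D\cap D\ne\emptyset$.

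For a real square matrix $A$ of size $d+1$, let $A^*$ be its adjoint for the Lorentz form. When the spectrum of $A^*A$ lies in the open right half-plane, put $\Pi(A)=A(A^*A)^{-1/2}\in\mathrm O(d,1)$, using the principal square root. The map $\Pi$ is smooth and $\Pi(I)=I$. Its domain is invariant under left and right multiplication by $\SO^+(d,1)$, and $\Pi(gAg')=g\Pi(A)g'$ for $g,g'$ in this group.

For any $(\Sigma,U)$-perturbation $\phi$, define on $Y$
\[
A_\phi(p)=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}p)\,\phi(\gamma)\gamma^{-1},\qquad
\Theta_\phi=\Pi\circ A_\phi,\qquad f_\phi(p)=\Theta_\phi(p)\,p .
\]
Only elements of $\Sigma$ contribute on $D$. So $A_\phi$ tends to $I$ in $C^1(D)$ as $U$ shrinks, uniformly in $\phi$. For small $U$, the map $\Theta_\phi$ is thus defined on $D$, takes values in $\SO^+(d,1)$, and is $C^1$-close to $I$ there.

For $\gamma_0\in\Gamma$, the map $\phi'(\gamma)=\phi(\gamma_0)^{-1}\phi(\gamma_0\gamma)$ is again a $(\Sigma,U)$-perturbation, and $A_\phi(\gamma_0p)=\phi(\gamma_0)A_{\phi'}(p)\gamma_0^{-1}$. Therefore $f_\phi$ is defined on all of $Y$, and
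\begin{equation}\label{equiv}
f_\phi(\gamma_0p)=\phi(\gamma_0)f_{\phi'}(p).
\end{equation}
For $\gamma_0\in F$ we have $\phi'=\phi$, which gives the equivariance of $f=f_\phi$.

At $p\in D$, the derivative of $f_\phi$ is the derivative of the M\"obius map $\Theta_\phi(p)$, precomposed with $I+E_p$. Here $E_p(v)$ is the value at $p$ of the vector field on the closed ball defined by $\Theta_\phi(p)^{-1}(d\Theta_\phi)_p(v)\in\mathfrak{so}(d,1)$. For small $U$, the Euclidean operator norm of $E_p$ is at most $\kappa$ on $D$. At points of $\HH^d$ this is also its hyperbolic operator norm, because the two metrics are conformal. By \eqref{equiv}, the stated bounds on $df$ hold on all of $\HH^d$. For the same reason, $f|_\Omega$ preserves orientation and has linear dilatation at most $\frac{1+\kappa}{1-\kappa}$.

Since $\HH^d$ is complete and $df^{-1}$ is bounded, $f$ is a covering map of $\HH^d$, hence a bi-Lipschitz diffeomorphism. For $d=3$ it therefore extends to a quasiconformal homeomorphism of the sphere, which agrees with $f|_\Omega$ by continuity. The limit set has zero area, so the dilatation on $\Omega$ bounds the quasiconformal constant.

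Finally, as $U$ shrinks, $\phi(\gamma)\to\gamma$ for each $\gamma$, so $f$ tends to the identity on compact subsets of $\HH^3$. The maps $f$ are uniformly bi-Lipschitz, so their boundary maps converge uniformly to the identity.
\end{proof}

\section{Proofs of the main results}\label{S7}

\subsection{Kleinian groups}

\begin{proof}[Proof of Theorem \ref{main}]
Identify $\PSL(2,\C)$ with $\SO^+(3,1)$, and $\g$ with $\g^*$ by the Killing form. A nonzero vector of $\g$ fixed by a loxodromic element generates screw motions along its axis. The group $[\Gamma,\Gamma]$ contains loxodromic elements with different axes, so \eqref{hyp} holds. By Theorem~\ref{general}, the inclusion of $\Gamma$ is approximable in $G$.

Apply Proposition~\ref{qc} with $\frac{1+\kappa}{1-\kappa}\le M$. The boundary map of $f$ is $M$-quasiconformal and conjugates $F$ to $H=\phi(F)<G$. It is as close to the identity as we wish when $U$ is small.
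\end{proof}

\begin{proof}[Proof of Corollary \ref{dim}]
Each $\alpha\in[1,2)$ is the dimension of the limit set of a quasi-Fuchsian group $\Gamma$. This follows from work of Brock and Ruelle, as explained in \cite[Section 8]{Rao}. Passing to a finite index subgroup does not change the limit set. An $M$-quasiconformal map changes the dimension by an amount which tends to $0$ as $M\to1$ \cite{GV73}. Now apply Theorem~\ref{main}.
\end{proof}

\begin{rem}
Let $\Gamma$ and $G$ be torsion-free cocompact Fuchsian groups. Theorem~\ref{general}(1) and Proposition~\ref{qc} with $d=2$ give nearly isometric diffeomorphisms $F\backslash\HH^2\to\phi(F)\backslash\HH^2$. The group $\phi(F)$ is cocompact, so it has finite index in $G$. This is a new proof of the Ehrenpreis conjecture, first proved in \cite{KM15}.
\end{rem}

\subsection{Higher rank}

Let $\GG$ be as in Corollary~\ref{higher}(2), and fix a base point $o$ in its symmetric space. The words Anosov, Morse and flag refer to a minimal parabolic subgroup. We use three results of Kapovich, Leeb and Porti \cite{KLP14,KLP23}.
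\begin{enumerate}
\item[(M1)] A representation of a hyperbolic group is Anosov if and only if its orbit map sends geodesics to Morse quasigeodesics with uniform constants.
\item[(M2)] Given Morse constants, there is a length $l$ such that any path which is Morse with these constants on all subintervals of length $l$ is globally Morse, with uniform weaker constants.
\item[(M3)] A Morse ray converges to a flag, which depends continuously on the ray among rays with fixed constants. For an Anosov representation these flags define the boundary map, which is continuous and sends distinct points to transverse flags.
\end{enumerate}

\begin{lem}\label{anosov}
Let $\rho:\Gamma\to\GG$ be Anosov. If $\phi$ is a sufficiently fine $G$-periodic perturbation of $\rho$, then $\phi|_F$ is Anosov, and in particular faithful. As the perturbation gets finer, its boundary map converges pointwise on $\partial F=\partial\Gamma$ to that of $\rho$.
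\end{lem}

\begin{proof}
By (M1), the paths $\rho(\gamma_k)o$, for $(\gamma_k)$ a geodesic in $\Gamma$, are uniformly Morse. Relax the constants so that they also apply to all paths within distance $1$ of these, and let $l$ be given by (M2). For a fine enough perturbation, each piece of length $l$ of the path $\phi(\gamma_k)o$ is within distance $1$ of a $\GG$-translate of the corresponding piece of $\rho(\gamma_k)o$. So the paths $\phi(\gamma_k)o$ are Morse, with constants independent of $\phi$.

Geodesics of $F$ stay within bounded distance of geodesics of $\Gamma$, so $\phi|_F$ is Anosov by (M1). Its kernel is finite, hence trivial. For a fixed ray $(\gamma_k)$ from $1$ we have $\phi(\gamma_k)\to\rho(\gamma_k)$ for each $k$, so the last claim follows from (M3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{higher}]
(1) Let $\rho$ be a Fuchsian representation followed by the irreducible representation $\PSL(2,\R)\to\PSL(n,\R)$. It is Hitchin and Anosov. The group $[\Gamma,\Gamma]$ is Zariski dense in $\PSL(2,\R)$, and $\mathfrak{sl}(n,\R)$ is a sum of nontrivial irreducible $\PSL(2,\R)$-modules. So \eqref{hyp} holds. Theorem~\ref{general} and Lemma~\ref{anosov} give Anosov representations $\phi|_F:F\to G$.

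A representation is Hitchin if and only if it has a continuous equivariant positive map from the circle to the flag manifold \cite[Theorem 1.15]{FG06}. A map is positive if it sends cyclically ordered quadruples to positive quadruples. The positive quadruples form an open and closed subset of the space of pairwise transverse quadruples; see \cite{Lus94,GLW}.

Fix one cyclically ordered quadruple in $\partial\Gamma$. By Lemma~\ref{anosov}, the boundary map of $\phi|_F$ sends it to a positive quadruple when the perturbation is fine enough. This boundary map is continuous and transverse, and the space of cyclically ordered quadruples is connected. So the map is positive, and $\phi|_F$ is Hitchin.

(2) By Theorem~\ref{general} and Lemma~\ref{anosov}, it suffices to find one Anosov representation satisfying \eqref{hyp}. We use bending.

For each simple restricted root $\alpha$, choose root vectors $X_\alpha\in\g_\alpha$ and $Y_\alpha\in\g_{-\alpha}$ whose bracket is the coroot $H_\alpha$. Let $H_0=\sum r_\alpha H_\alpha$ be the element on which every simple root equals $2$. Then $H_0$, $\sum X_\alpha$ and $\sum r_\alpha Y_\alpha$ form an $\mathfrak{sl}_2$-triple with only even weights on $\g$. It defines a homomorphism $j:\PSL(2,\R)\to\GG$. Since $H_0$ is regular, $j$ is Anosov on cocompact Fuchsian groups \cite[Proposition 4.7]{GW12}.

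Write $\g=\z\oplus\ww$, where $\z$ is the centralizer of the triple and $\ww$ is the sum of the nontrivial irreducible submodules. Let $\g_0=\ker\ad H_0$. We claim that the subspaces $\Ad(\exp Z)\z$, for $Z$ in any neighborhood of $0$ in $\g_0$, have zero intersection.

Suppose that $Y$ lies in all of them. Then $Y\in\z$, and differentiating gives $[\g_0,Y]\subset\z$. Since $\ad Y$ commutes with the triple, it preserves $\ww$, and so it kills $\g_0\cap\ww$. The weights are even, so $\g_0\cap\ww$ generates $\ww$ as a module, and $Y$ centralizes $\ww$. The subalgebra generated by $\ww$ is an ideal containing $H_0$, hence is all of $\g$. Thus $Y=0$, proving the claim.

Let $m=\dim\g$. By the claim, there are $z_1,\dots,z_m\in\exp\g_0$, arbitrarily close to $1$, with $\z\cap\bigcap_i\Ad(z_i)\z=0$. Take a Fuchsian group $\Gamma$ of genus $m+1$, decomposed into $m+1$ blocks of genus one. Write $j(c_i)=g_i\exp(t_iH_0)g_i^{-1}$ with $g_i$ in the image of $j$. Define $\rho$ by conjugating $j|_{\Gamma_i}$ by $g_iz_ig_i^{-1}$ for $i\le m$, leaving the last block unchanged. The images of the $c_i$ do not change, so $\rho$ is a homomorphism. It is Anosov when the $z_i$ are close to $1$, since this condition is open.

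Each $[\Gamma_i,\Gamma_i]$ is Zariski dense in $\PSL(2,\R)$, and each $g_i$ fixes $\z$ pointwise. So a vector fixed by $\rho([\Gamma,\Gamma])$ lies in $\z$ and in every $\Ad(g_iz_i)\z$, hence in every $\Ad(z_i)\z$. It is therefore zero, and \eqref{hyp} holds.
\end{proof}

\subsection{The counterexample}

\begin{proof}[Proof of Proposition \ref{counter}]
Let $\Gamma<\SU(1,1)<\SU(2,1)$ be a surface group acting cocompactly on a complex geodesic. Let $G$ be an arithmetic lattice of the second type over an imaginary quadratic field $E$; see \cite{McR}. It is cocompact and lies in a central division algebra $D$ of degree $3$ over $E$, with $D\otimes_E\C=M_3(\C)$. The $E$-span of a subgroup of $G$ is a division subalgebra, so it is either a field or $D$. Hence a subgroup of $G$ which preserves a complex geodesic is abelian.

A flat $\SU(2,1)$-bundle over a closed oriented surface has a characteristic number in $\pi_1\SU(2,1)=\Z$, which is a fixed nonzero multiple of its Toledo invariant. To compute it, lift the holonomies of the edges of a cell structure to the universal covering group, and add up the central elements obtained around the faces.

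Let $\phi$ be a sufficiently fine $G$-periodic perturbation of the inclusion. Lift each increment $\phi(\gamma)^{-1}\phi(\gamma s)$ close to a fixed lift of $s$. Each face of the cover corresponding to $F$ then contributes the same element as it does for the inclusion. So $\phi|_F$ has the same Toledo invariant as the inclusion of $F$, and this value is extremal.

By Toledo's theorem \cite{Tol89}, a representation with extremal invariant preserves a complex geodesic and acts on it as a cocompact Fuchsian group. So $\phi(F)$ is a nonabelian subgroup of $G$ preserving a complex geodesic, which is impossible.
\end{proof}

\begin{rem}
We have made no attempt to bound the index of $F$. Our results do not cover quasi-Fuchsian groups with parabolic elements, or nonuniform lattices in higher rank. We also do not know whether Theorem~\ref{main} holds for every convex cocompact Kleinian group $\Gamma$ of infinite covolume. The proof uses splittings along simple closed curves, which acylindrical groups do not have.
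\end{rem}

\end{document}
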